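\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gal}{\operatorname{Gal}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{On Kummer's theorem and points of low degree on Fermat curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{sec:intro}

Fix a prime $p\ge5$ and a primitive $p$-th root of unity $\zeta$, and put $K=\Q(\zeta)$. Write $F$ for the Fermat curve
\begin{equation}
X^p+Y^p+Z^p=0
\end{equation}
and $\ell$ for the line $X+Y+Z=0$. The group $S_3$ acts on both by permuting the coordinates. If $\rho$ is a primitive cube root of unity, then $F\cap\ell$ contains the points
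\[
C_1=(0:1:-1),\qquad C_2=(1:0:-1),\qquad C_3=(1:-1:0),
\]
\[
P_+=(1:\rho:\rho^2),\qquad P_-=(1:\rho^2:\rho).
\]
We call these five points \emph{trivial}. The degree of an algebraic point $P$ is $[\Q(P):\Q]$.

Debarre and Klassen \cite{DK} proved that $F$ has only finitely many points of degree at most $p-2$, and observed that all the known ones lie on $\ell$. The assertion that they all do has become known as the Debarre--Klassen conjecture. In degree $1$ it is Fermat's Last Theorem. In higher degree the basic result is the following.

\begin{theorem}[\cite{GR}]
If $p\le 11$, every point of $F$ of degree at most $(p-1)/2$ lies on $\ell$.
\end{theorem}

The conjecture holds for $p=5$ and $p=7$ \cite{KT,T98}. The quadratic points were found for $p=13$ by Tzermias \cite{T04}, and for $p=19$ by McCallum and Tzermias \cite{MT}, who had to construct elements of a Shafarevich--Tate group in order to bound a Mordell--Weil rank. As far as we know, even the quadratic points have been determined only for a few individual exponents. Results that treat many exponents at once, whether by cyclotomic methods \cite{HP} or by modular ones \cite{JM,FS}, put conditions on the field of definition.

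In this paper we treat all regular primes, with no condition on the field beyond a bound on its degree.

\begin{theorem}\label{thm:main}
Suppose that $p$ is regular, and let $P\ne C_1,C_2,C_3$ be a point of $F$ of degree $d\le(p-1)/2$. Then every point obtained by permuting the coordinates of $P$ is a Galois conjugate of $P$. Consequently, either $P=P_\pm$, or $S_3$ acts faithfully on the field $\Q(P)$ and $6$ divides $d$.
\end{theorem}

The case $d=1$ is Kummer's theorem. In general we obtain the Debarre--Klassen conjecture for regular $p$ in every degree $d\le(p-1)/2$ that is not a multiple of $6$, and the following form of Fermat's Last Theorem.

\begin{corollary}\label{cor:fields}
Suppose that $p$ is regular.
\begin{enumerate}
\item The only quadratic points of $F$ are $P_\pm$. If $p\ge11$, then $F$ has no points of degree $3$, $4$ or $5$.
\item Let $M$ be a number field of degree at most $(p-1)/2$. If $6\nmid[M:\Q]$, or $M/\Q$ is abelian, or $M$ has no subfields other than $\Q$ and $M$, then every point of $F(M)$ is trivial.
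\end{enumerate}
\end{corollary}

The second alternative in Theorem~\ref{thm:main} does occur: for $p=13$ the nontrivial points of $F\cap\ell$ have degree $6$. We do not prove that all points of this kind lie on $\ell$, and we prove nothing about points of degree greater than $(p-1)/2$. We do show that a point in our range is determined, up to conjugacy, by the reductions of its conjugates. Fix an embedding $\overline\Q\subset\overline\Q_p$. Every point of $F$ reduces to a point of $\ell(\overline\F_p)$, and we define the reduction $\overline D$ of a divisor $D$ by linearity.

\begin{theorem}\label{thm:rigid}
Suppose that $p$ is regular. Two effective $\Q$-rational divisors on $F$ of degree at most $(p-1)/2$ that have the same reduction are equal.
\end{theorem}

This gives a test for the remaining degrees. Put
\[
\Psi_p(T)=\sum_{\substack{2i+3j=p\\ i,j\ge1}}\frac{(i+j-1)!}{i!\,j!}\,T^{\lfloor i/3\rfloor}\in\F_p[T].
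\]

\begin{corollary}\label{cor:test}
Suppose that $p$ is regular and $d\le(p-1)/2$. If $\Psi_p$ has no irreducible factor of degree at most $d/6$, then every point of $F$ of degree at most $d$ is trivial. In particular this is so for $p=19$, $d=9$, and for $p=23$, $d=11$.
\end{corollary}

Regularity can be replaced by a weaker hypothesis. Let $\mathcal G$ be the Galois group of the maximal extension of $K$ unramified outside $p$, and let $\kappa:\Gal(K/\Q)\to\F_p^\times$ be the cyclotomic character. Let $\eta$ generate the $\kappa^{p-3}$-eigenspace of the cyclotomic units modulo $p$-th powers, and let $B_k$ be the $k$-th Bernoulli number.

\begin{theorem}\label{thm:irregular}
Let $\gamma$ be the $p$-rank of the class group of $K$. Suppose that $p\nmid B_{p-3}$ and that
\begin{equation}\label{eq:cup}
\eta\cup H^1(\mathcal G,\mu_p)=H^2(\mathcal G,\mu_p^{\otimes2}).
\end{equation}
Then the conclusion of Theorem~\ref{thm:rigid} holds, and that of Theorem~\ref{thm:main} holds whenever $(\gamma+1)(\gamma+2)d\le p-3$.
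\end{theorem}

Condition \eqref{eq:cup} is vacuous for regular $p$. For $p<1000$ it can be decided from the computations of \cite{MS} together with \cite{Sh}. For example, it holds for $p=37$, where $\gamma=1$ and the value $e_{3,32}$ of the pairing in \cite{MS} is nonzero. Hence the Fermat curve of degree $37$ has only trivial points of degree at most $5$.

The proofs use no bound for a Mordell--Weil rank. In Section~\ref{sec:log} we find one explicit congruence satisfied by the $p$-adic logarithms of all rational points on the Jacobian of each of the $p-2$ cyclic quotients of $F$. In Sections~\ref{sec:discs} and~\ref{sec:rigid} we apply it to a difference of divisors. The result is a polynomial in the parameter of the quotient, of degree at most $p-3$ and with $p-2$ zeros, and this leads to Theorem~\ref{thm:rigid}. In Section~\ref{sec:points} we show that the reduction of a Galois orbit is symmetric away from the $C_i$, and deduce Theorem~\ref{thm:main}. Section~\ref{sec:irregular} deals with irregular primes.

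Several of the ideas have earlier sources. The descent on the quotients is due to Faddeev \cite{Fa} and McCallum \cite{M88}. McCallum \cite{M94} combined it with Coleman's integrals to prove the second case of Fermat's Last Theorem for regular primes, and that paper is the closest in method to this one. Dividing a rational point repeatedly and comparing the result with a Selmer group is also the basis of \cite{PS,St}, and Chabauty's method for symmetric powers was developed by Klassen and by Siksek \cite{Si}. Lemma~\ref{lem:kummer} is Kummer's argument for the first case, applied to a minimal polynomial, and Lemma~\ref{lem:eichler} adapts Eichler's variant \cite{Ei}. The unit $\eta$ is used in descents on these Jacobians in \cite{MT,LM}.

\section{A congruence for the logarithms}\label{sec:log}

Let $v$ be the valuation of $\overline\Q_p$ with $v(p)=1$. Put $\pi=\zeta-1$, and let $w$ be the place of $K$ above $p$. We use the coordinates $x=-X/Z$ and $y=-Y/Z$, in which $F$ is $x^p+y^p=1$ and $\ell$ is $x+y=1$.

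Fix $b$ with $1\le b\le p-2$, and put $\beta=b+1$. Let $F_b$ be the smooth projective model of
\[
V^p=U(1-U)^b.
\]
It has genus $g=(p-1)/2$, and $U=x^p$, $V=xy^b$ defines a map $F\to F_b$. The automorphism $V\mapsto\zeta V$ makes the Jacobian $J$ of $F_b$ a $\Z[\zeta]$-module. We write $\lambda$ for $\zeta-1$ acting on $J$.

For $1\le r\le p-1$, the letter $s$ always denotes the least positive residue of $rb$ modulo $p$. Note that $r+s\neq p$. Let $H$ be the set of $r$ with $r+s<p$. It has $g$ elements, and the differentials
\[
\omega_r=V^r(1-U)^{-\lfloor rb/p\rfloor-1}\frac{dU}{pU},\qquad r\in H,
\]
are a basis of the holomorphic differentials on $F_b$. The pull-back of $\omega_r$ to $F$ is $x^{r-1}y^{s-p}\,dx$.

Let $\log_r:J(\overline\Q_p)\to\overline\Q_p$ be the $p$-adic abelian integral of $\omega_r$. The common kernel of the $\log_r$ is the torsion subgroup, and
\[
\log_r(\lambda R)=(\zeta^r-1)\log_r R .
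\]
Between two points in the image of an open disc, the abelian integral is given by termwise integration (see \cite[\S3]{KRZ}).

We need the following facts about $\lambda$-descent \cite{Fa,M88}. The Jacobian $J$ has good reduction outside $p$, and $J[\lambda]$ is a subgroup of order $p$ of $J(\Q)$. For any field $M\supset K$, evaluation of $U$ on divisors of degree zero gives an injection
\[
\delta:J(M)/\lambda J(M)\longrightarrow M^\times/M^{\times p},
\]
compatible with extension of $M$. For $R\in J(K)$, the extension $K(\delta(R)^{1/p})/K$ is unramified outside $w$.

Put
\[
L(x)=\frac{1-x^p-(1-x)^p}{p}\equiv\sum_{n=1}^{p-1}\frac{x^n}{n}\pmod p,
\qquad a_r=\frac{(r+s-1)!}{r!\,s!}.
\]

\begin{lemma}\label{lem:lagrange}
In $\F_p[x]$ we have $L(x)=\sum_{r\in H}a_r\,x^r(1-x)^s$.
\end{lemma}

\begin{proof}
Lagrange inversion gives, over $\Q$,
\[
-\log(1-x)=\sum_{r\ge1}\frac1r\binom{rb+r-1}{r-1}\,x^r(1-x)^{rb}.
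\]
Truncate modulo $x^p$ and reduce modulo $p$. We may then replace $rb$ by $s$. The $r$-th coefficient becomes $(s+1)\cdots(s+r-1)/r!$, which is $a_r$ for $r\in H$ and zero otherwise. So the two sides of the lemma agree modulo $x^p$, and both have degree less than $p$.
\end{proof}

Let $E$ be the unramified quadratic extension of $K_w$, with ring of integers $\mathcal O$.

\begin{lemma}\label{lem:local}
For every $(\tau_r)\in\Z_p[\zeta]^H$ there is a point $R\in J(E)$ such that $\log_rR=\pi\tau_r$ for all $r\in H$ and $E(\delta(R)^{1/p})/E$ is unramified. This extension is trivial if and only if $\sum_r ra_r\tau_r\equiv0\pmod\pi$.
\end{lemma}

\begin{proof}
Let $W_2$ be the ring of Witt vectors of $\F_{p^2}$, and let $t_0\in W_2$ have reduction outside $\F_p$. We parametrize an open disc in $F_b$ by $t$, with $v(t-t_0)>0$. Put $V=t(1-t)^b$. By Hensel's lemma in $W_2[[t-t_0]]$, the equation of $F_b$ has a unique solution $U=t^p(1+pu)$ with $u\in W_2[[t-t_0]]$. Since $(1-t)^p=1-t^p-pL(t)$, comparison modulo $p^2$ gives
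\[
u\equiv-\frac{b\,L(t)}{1-\beta t^p}\pmod p.
\]
From $p\,dV/V=(1-\beta U)\,dU/(U(1-U))$ we see that $\omega_r\in W_2[[t-t_0]]\,dt$ and
\begin{equation}\label{eq:exact}
\omega_r\equiv\frac{t^r(1-t)^s}{1-\beta t^p}\,\frac{dV}{V}\equiv\frac1r\,d\left(\frac{t^r(1-t)^s}{1-\beta t^p}\right)\pmod p.
\end{equation}
By Lemma~\ref{lem:lagrange} it follows that
\begin{equation}\label{eq:du}
du\equiv-b\sum_{r\in H}ra_r\,\omega_r\pmod p.
\end{equation}

The polynomials $t^r(1-t)^s$, $r\in H$, are linearly independent over $\F_{p^2}$ and have degree less than $p$. They therefore remain independent as functions on $\F_{p^2}\setminus\F_p$. So we can choose centres $t_1,\dots,t_g$ as above for which the matrix with entries $c_{ri}=(\omega_r/dt)(t_i)$ is invertible modulo $p$.

For $h\in\mathcal O^g$, let $R(h)\in J(E)$ be the class of the sum over $i$ of the differences between the points with parameters $t_i+\pi h_i$ and $t_i$. By \eqref{eq:exact}, the coefficient of $(t-t_i)^{n-1}dt$ in $\omega_r$ is divisible by $p$ whenever $n$ is. Hence $\pi^{-1}\log_rR(h)$ is a power series in $h$, with coefficients in $\mathcal O$ tending to zero, that is congruent to $\sum_ic_{ri}h_i$ modulo $\pi$. By Hensel's lemma there is an $h$ with $\log_rR(h)=\pi\tau_r$ for all $r$. Put $R=R(h)$. By \eqref{eq:du}, $\delta(R)$ is represented by
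\[
\prod_i\frac{1+pu(t_i+\pi h_i)}{1+pu(t_i)}\equiv1-bp\pi\sum_{r\in H}ra_r\tau_r\pmod{p\pi^2}.
\]

Finally, $(1+\pi z)^p\equiv1+p\pi(z-z^p)\pmod{p\pi^2}$ for integral $z$, and over any unramified extension of $E$ the units congruent to $1$ modulo $p\pi^2$ are $p$-th powers. Thus a unit $1+p\pi c$ becomes a $p$-th power in an unramified extension. It is a $p$-th power in $E$ exactly when the reduction of $c$ has trace zero from $\F_{p^2}$ to $\F_p$. In our case the reduction lies in $\F_p$, so its trace is twice itself.
\end{proof}

\begin{proposition}\label{prop:congruence}
Suppose that $p$ is regular. Let $Q\in J(\Q)$, and suppose that $\log_rQ=p^\nu\tau_r$ for all $r\in H$, with $\nu\ge1$ and $\tau_r\in\Z_p$. Then
\begin{equation}\label{eq:congruence}
\sum_{r\in H}r^2a_r\tau_r\equiv0\pmod p.
\end{equation}
\end{proposition}

\begin{proof}
Suppose that \eqref{eq:congruence} fails. Put $m=\nu(p-1)-1$. Since $p\equiv-\pi^{p-1}\pmod{\pi^p}$,
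\[
\tau'_r=\frac{p^\nu\tau_r}{\pi(\zeta^r-1)^m}\equiv(-1)^\nu r\tau_r\pmod\pi .
\]
Lemma~\ref{lem:local}, applied to $(\tau_r')$, gives $R\in J(E)$ such that $\lambda^mR-Q$ is torsion and $\delta(R)$ defines a nontrivial unramified extension of $E$.

Let $Np^e$ be the order of $\lambda^mR-Q$, with $p\nmid N$, and write $p=\varepsilon\lambda^{p-1}$ with $\varepsilon\in\Z[\zeta]^\times$. Replace $R$, $Q$ and $m$ by $N\varepsilon^eR$, $Np^eQ$ and $m+e(p-1)$. This raises $\delta(R)$ to a power prime to $p$, and now
\begin{equation}\label{eq:division}
\lambda^mR=Q\in J(\Q),\qquad m\equiv-1\pmod{p-1}.
\end{equation}

Let $n\ge0$ be least such that $Q_1=\lambda^nR$ lies in $J(K)$. We claim that
\begin{equation}\label{eq:claim}
K(\delta(Q_1)^{1/p})/K\ \text{ is nontrivial and everywhere unramified.}
\end{equation}
It is unramified outside $w$. If $n=0$, the claim follows from the choice of $R$. If $n\ge1$, then $\delta(Q_1)$ is trivial over $E$, so the extension is unramified at $w$. If it were trivial, we would have $Q_1=\lambda Q_2$ with $Q_2\in J(K)$. Then $\lambda^{n-1}R\in Q_2+J[\lambda]\subset J(K)$, contrary to the choice of $n$. This proves \eqref{eq:claim}, which is impossible for regular $p$.
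\end{proof}

\section{Expansions on discs}\label{sec:discs}

We identify a point of $\ell(\overline\F_p)$ with its $x$-coordinate $\xi\in\PP^1(\overline\F_p)$, so that $C_1,C_2,C_3$ reduce to $0,1,\infty$. Let $W$ be the ring of integers of the maximal unramified extension of $\Q_p$. Call a point $P\in F(\overline\Q_p)$ \emph{admissible} if the ramification index of $\Q_p(P)/\Q_p$ is less than $p-1$.

\begin{lemma}\label{lem:discs}
Let $\xi$ be the reduction of an admissible point. Then $\xi=\infty$ or $L(\xi)=0$. There is an analytic embedding of the disc $v(z)>1/(p-1)$ in $F$, defined over $W[1/p]$, whose image contains all admissible points with reduction $\xi$. On this disc, for $r,s\ge1$ with $r+s<p$,
\[
x^{r-1}y^{s-p}\,dx=\sum_{n\ge1}c_{\xi,n}(r,s)\,z^{n-1}dz,\qquad v(c_{\xi,n})\ge-\left\lfloor\frac{n-1}{p-1}\right\rfloor .
\]
For $n\le p-1$ we have, modulo $p$,
\[
c_{\xi,n}(r,s)\equiv\frac{\xi^r(1-\xi)^s\bigl(r(1-\xi^p)-s\xi^p\bigr)^{n-1}}{(n-1)!}\qquad(\xi\ne0,1,\infty),
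\]
and, in terms of Kronecker symbols,
\[
c_{0,n}=\delta_{n,r},\qquad c_{1,n}=-\delta_{n,s},\qquad c_{\infty,n}=(-1)^{r+1}\delta_{n,p-r-s}.
\]
\end{lemma}

\begin{proof}
Let $P$ be admissible with reduction $\xi$. An element $a$ of positive valuation in the field generated by $P$ over $W[1/p]$ has $v(a)>1/(p-1)$. In this range $\exp$ and $\log$ are mutually inverse, and
\begin{equation}\label{eq:power}
v((1+a)^p-1)=1+v(a).
\end{equation}
If $\xi\neq\infty$, then \eqref{eq:power} with $a=x+y-1$ shows that $((x+y)^p-x^p-y^p)/p$ has positive valuation at $P$. Its reduction is $L(\xi)$, so $L(\xi)=0$.

Suppose that $\xi\ne0,1,\infty$, and lift $\xi$ to $x_0\in W$. Then $1-x_0^p\equiv(1-x_0)^p\pmod{p^2}$. So $1-x_0^p=y_0^p$ for some $y_0\in W$ with $y_0\equiv1-x_0\pmod p$. Put
\[
x=x_0\exp(y_0^pz),\qquad y=y_0\exp(u(z)),
\]
where
\[
u(z)=\frac1p\log\left(1-\frac{x_0^p}{y_0^p}\bigl(\exp(py_0^pz)-1\bigr)\right)\in zW[[z]],\qquad u(z)\equiv-x_0^pz\pmod p.
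\]
This disc contains $P$, since $\log(x/x_0)$ and $\log(y/y_0)$ at $P$ have valuation greater than $1/(p-1)$, and the equation of $F$ determines the second from the first. On the disc,
\[
x^{r-1}y^{s-p}\,dx=x_0^ry_0^s\exp\bigl(ry_0^pz+(s-p)u(z)\bigr)\,dz .
\]
The congruence follows, and so does the bound, because $v(k!)\le k/(p-1)$.

For $\xi=0,1,\infty$ take $z=x$, $z=y$, $z=1/y$ respectively. Then $y$, $x$, $-x/y$ respectively equals $(1-z^p)^{1/p}$, and the differential is
\[
z^{r-1}(1-z^p)^{\frac sp-1}dz,\qquad -z^{s-1}(1-z^p)^{\frac rp-1}dz,\qquad(-1)^{r+1}z^{p-r-s-1}(1-z^p)^{\frac rp-1}dz .
\]
In each binomial series the coefficient of $z^{pk}$ has valuation at least $-k-v(k!)\ge-pk/(p-1)$. This gives the remaining assertions.
\end{proof}

The next lemma allows us to integrate between two sets of points in a disc, even when the individual points are ramified.

\begin{lemma}\label{lem:linear}
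Let $1\le m\le(p-1)/2$. Suppose that
\[
G(T)=\prod_{i=1}^m(1-z_iT),\qquad G^*(T)=\prod_{i=1}^m(1-z_i^*T)
\]
lie in $1+pW[T]$, and that $G-G^*=p^\nu\sum_{n=1}^mh_nT^n$ with $\nu\ge1$ and $h_n\in W$. If $c_n\in W[1/p]$ and $v(c_n)\ge-\lfloor(n-1)/(p-1)\rfloor$, then
\[
\sum_{i=1}^m\int_{z_i^*}^{z_i}\sum_{n\ge1}c_nz^{n-1}dz\equiv-p^\nu\sum_{n=1}^mh_nc_n\pmod{p^{\nu+1}}.
\]
\end{lemma}

\begin{proof}
The integrals converge, since $v(z_i)$ and $v(z_i^*)$ are at least $1/m$. Put $h=\sum h_nT^n$. The left side is $\sum_n c_ne_n$, where
\[
\sum_{n\ge1}e_nT^n=-\log\frac{G}{G^*}=\sum_{k\ge1}\frac{(-1)^k}{k}\left(\frac{p^\nu h}{G^*}\right)^k .
\]
Fix $n$ and $k$, and put $N=\lceil n/m\rceil$ and $M=\max(k,N)$. Both $ph$ and $G^*-1$ have degree at most $m$ and are divisible by $p$. So the coefficient of $T^n$ in $(ph/G^*)^k$ is divisible by $p^M$. Since $p-1\ge2m$, we also have $v(c_n)\ge-(N-1)/2$. The contribution of the pair $(n,k)$ therefore has valuation at least
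\[
k(\nu-1)+M-v(k)-\frac{N-1}2\ \ge\ \nu+\frac{M-1}{2}-\log_5M .
\]
This exceeds $\nu$ when $M\ge2$. When $M=1$ we have $k=1$ and $n\le m$, and the contribution is $-p^\nu h_nc_n$ modulo $p^{\nu+1}$.
\end{proof}

\section{Divisors with the same reduction}\label{sec:rigid}

We now let $b$ vary, so that $\beta=b+1$ runs through $\F_p\setminus\{0,1\}$. A polynomial in $\beta$ of degree at most $p-3$ will be regarded as a binary form of degree $p-3$. Thus its order of vanishing at $\infty$ is $p-3$ minus its degree. For $\xi\in\PP^1(\overline\F_p)$ and $n\ge1$ put
\[
\mu(\xi,n)=\begin{cases}n&\text{if }\xi\in\PP^1(\F_p),\\ 2n-1&\text{otherwise.}\end{cases}
\]

\begin{proposition}\label{prop:forms}
Let $\xi$ be as in Lemma~\ref{lem:discs}, and let $1\le n\le(p-1)/2$. There is a polynomial $A_{\xi,n}$ over $\overline\F_p$, of degree at most $p-3$, such that for every $b$
\[
A_{\xi,n}(\beta)\equiv\sum_{r\in H}r^2a_r\,c_{\xi,n}(r,s)\pmod p .
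\]
Its order of vanishing at $1/\xi$ is exactly $p-2-\mu(\xi,n)$.
\end{proposition}

\begin{proof}
Suppose first that $\xi\ne0,1,\infty$. The derivation
\[
\theta=\frac{x(1-x)}{1-\beta x}\,\frac d{dx}
\]
of $\F_p(x)$ multiplies $x^r(1-x)^s$ by $r$. Also $r(1-\xi^p)-s\xi^p=r(1-\beta\xi^p)$. By Lemmas~\ref{lem:lagrange} and~\ref{lem:discs}, the sum is therefore
\[
\frac{(1-\beta\xi^p)^{n-1}}{(n-1)!}\,(\theta^{n+1}L)(\xi).
\]
Since $\beta\in\F_p^\times$,
\[
\theta L=\frac{x-x^p}{1-\beta x}=\frac{(1-\beta x)^{p-1}-1}{\beta},\qquad\theta^2L=x(1-x)(1-\beta x)^{p-3}.
\]
By induction, $\theta^{n+1}L=(1-\beta x)^{p-1-2n}q_n(x,\beta)$, where the polynomials $q_n\in\F_p[x,\beta]$ are defined by
\[
q_1=x(1-x),\qquad q_{n+1}=x(1-x)\left((1-\beta x)\frac{\partial q_n}{\partial x}+(2n+1)\beta q_n\right).
\]
The degree of $q_n$ in $\beta$ is at most $n-1$, and
\[
q_n(\xi,1/\xi)=1\cdot3\cdots(2n-1)\,\xi(1-\xi)^n\ne0.
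\]
Hence
\[
A_{\xi,n}=\frac1{(n-1)!}(1-\beta\xi^p)^{n-1}(1-\beta\xi)^{p-1-2n}q_n(\xi,\beta)
\]
has the required properties.

For $\xi=0,1,\infty$ at most one term of the sum is nonzero, namely that with $r\equiv n$, $r\equiv n/b$, $r\equiv-n/\beta$ respectively. In the first case that term is $n\binom{s+n-1}{n-1}$, and in the second it is $-\frac{r^2}{n}\binom{r+n-1}{n-1}$. In the third it is $\frac{r^2}{n}\binom{r+n-1}{n-1}$, because $\binom{p-n}{r}\equiv(-1)^r\binom{r+n-1}{n-1}$. In each case the binomial coefficient vanishes modulo $p$ when $r\notin H$, so the formula gives the sum for every $b$. Using $b^{p-1}=\beta^{p-1}=1$, we may take
\begin{align*}
A_{0,n}&=\frac{n}{(n-1)!}\prod_{i=1}^{n-1}(n\beta-i),\\
A_{1,n}&=\frac{-n}{(n-1)!}\,(\beta-1)^{p-2-n}\prod_{i=1}^{n-1}\bigl(n+i(\beta-1)\bigr),\\
A_{\infty,n}&=\frac{n}{(n-1)!}\,\beta^{p-2-n}\prod_{i=1}^{n-1}(i\beta-n).
\end{align*}
These vanish to order exactly $p-2-n$ at $\infty$, $1$, $0$ respectively.
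\end{proof}

\begin{lemma}\label{lem:direct}
Let $\beta_j$ be distinct points of $\PP^1(\overline\F_p)$, and let $\mu_j$ be positive integers with $\sum\mu_j\le p-2$. Let $\mathcal V_j$ be the space of binary forms of degree $p-3$ vanishing to order at least $p-2-\mu_j$ at $\beta_j$. Then the sum of the $\mathcal V_j$ is direct.
\end{lemma}

\begin{proof}
After a change of coordinate, no $\beta_j$ is $\infty$. Since $p-3<p$, the space $\mathcal V_j$ has as a basis the derivatives $(\partial/\partial t)^i(\beta-t)^{p-3}$ at $t=\beta_j$, for $0\le i<\mu_j$. A linear relation among all these gives a functional $f\mapsto\sum k_{ij}f^{(i)}(\beta_j)$ that kills $(\beta-t)^{p-3}$ identically in $\beta$. No binomial coefficient $\binom{p-3}{k}$ vanishes modulo $p$, so the functional kills all polynomials in $t$ of degree at most $p-3$. By Hermite interpolation, all $k_{ij}$ are zero.
\end{proof}

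\begin{proposition}\label{prop:rigid}
Suppose that $p$ is regular. Let $D$ and $D^*$ be effective $\Q$-rational divisors on $F$ with the same reduction $\sum m_\xi[\xi]$, the sum being over the support. If every $m_\xi\le(p-1)/2$ and
\[
\sum_\xi\mu(\xi,m_\xi)\le p-2,
\]
then $D=D^*$.
\end{proposition}

\begin{proof}
The inertia group permutes the points of $D$ that reduce to $\xi$. These points therefore have ramification index at most $m_\xi$ and are admissible. Their parameters $z_i$ in the disc of Lemma~\ref{lem:discs}, taken with multiplicity, give a polynomial $G_\xi=\prod(1-z_iT)\in1+pW[T]$. Define $G_\xi^*$ from $D^*$ in the same way.

Suppose that $D\ne D^*$. Then there is an integer $\nu\ge1$ such that
\[
G_\xi-G_\xi^*=p^\nu\sum_{n=1}^{m_\xi}h_{\xi,n}T^n
\]
for all $\xi$, with the $h_{\xi,n}$ in $W$ and not all divisible by $p$. For each $b$, let $Q\in J(\Q)$ be the class of the image of $D-D^*$ on $F_b$. By Lemma~\ref{lem:linear}, $\log_rQ=p^\nu\tau_r$, where
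\[
\tau_r\equiv-\sum_{\xi,n}h_{\xi,n}\,c_{\xi,n}(r,s)\pmod p.
\]
Here $\tau_r\in\Z_p$, since $Q$ and $\omega_r$ are rational. Propositions~\ref{prop:congruence} and~\ref{prop:forms} show that the polynomial
\[
\sum_\xi\sum_{n=1}^{m_\xi}\overline h_{\xi,n}A_{\xi,n}
\]
vanishes on $\F_p\setminus\{0,1\}$. Its degree is at most $p-3$, so it is zero.

By Lemma~\ref{lem:direct}, applied to the points $1/\xi$, each inner sum is zero. For fixed $\xi$ the $A_{\xi,n}$ vanish to different orders at $1/\xi$, so they are linearly independent. Thus every $\overline h_{\xi,n}$ is zero, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
For divisors of degree $d\geq1$ we have $\sum\mu(\xi,m_\xi)\le2d-1\le p-2$, so Proposition~\ref{prop:rigid} applies.
\end{proof}

\section{Points of low degree}\label{sec:points}

Let $P\ne C_1,C_2,C_3$ be a point of degree $d\le(p-1)/2$, and let $D$ be the sum of its conjugates $(X_j:Y_j:Z_j)$. No coordinate of $P$ vanishes, since the points with $XYZ=0$ other than the $C_i$ have degree $p-1$. Write
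\[
\overline D=\overline D_0+m_1\overline C_1+m_2\overline C_2+m_3\overline C_3,
\]
where $\overline D_0$ is supported away from the $\overline C_i$.

Let $f\in\Z[T]$ be a primitive polynomial proportional to $\prod_j(Y_jT+X_j)$. Since $d<p-1$, we have $f(\zeta)\ne0$. We claim that
\begin{equation}\label{eq:ideal}
(f(\zeta))=(\pi)^k\mathfrak a^p
\end{equation}
for an integer $k$ and an ideal $\mathfrak a$ of $K$ prime to $\pi$. Indeed, the conjugates of $P$ generate a Galois extension of $K$ of degree prime to $p$. Let $\mathfrak q\nmid p$ be a prime of this extension, and scale each pair $X_j,Y_j$ to be integral and coprime at $\mathfrak q$. By Gauss's lemma, $f$ is then a $\mathfrak q$-unit times $\prod(Y_jT+X_j)$. The $p$ numbers $X_j+\zeta^iY_j$ have product $-Z_j^p$, and at most one of them is divisible by $\mathfrak q$. So the order of $f(\zeta)$ at $\mathfrak q$ is divisible by $p$, and \eqref{eq:ideal} follows.

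We shall also use the following familiar fact. If $\alpha\in K^\times$ is the product of a power of $\pi$, a unit and a $p$-th power, then
\begin{equation}\label{eq:real}
\alpha/\overline\alpha\equiv\pm\zeta^j\pmod{\pi^p}
\end{equation}
for some $j$. This holds because the quotient of $\pi$ or of a unit by its complex conjugate is a root of unity, while the quotient of any element by its conjugate is $\pm1$ modulo $\pi$.

\begin{lemma}\label{lem:kummer}
If $p$ is regular, then $\overline D_0$ is invariant under $S_3$.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat the interchange of $X$ and $Y$. In the coordinate $T=-X/Y$ on $\ell$ this is $T\mapsto1/T$, and the $\overline C_i$ are $T=0,\infty,1$. So it is enough to show that $t$ and $1/t$ have the same multiplicity as roots of $f$ modulo $p$, for all $t\in\overline\F_p^\times$.

The ideal $\mathfrak a$ in \eqref{eq:ideal} is principal. By \eqref{eq:real}, there are a sign and an integer $j$ such that the element
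\[
f_*=f(T)\mp T^jf(T^{-1})\in\Z[T]/(T^p-1)
\]
satisfies $f_*(\zeta)\equiv0\pmod{p\pi}$. Hence
\[
f_*\equiv c\,(1+T+\dots+T^{p-1})\pmod{p(T-1)},\qquad c=f_*(1)/p\in\Z .
\]

We show that $p\mid c$. With the upper sign, $c=0$. With the lower sign, $pc=2f(1)$, so $p\mid f(1)$. Scale the conjugates of $P$ to be primitive at $v$. Then one of them has $v(X+Y)>0$ and $v(X)=v(Y)=0$. It is admissible, and \eqref{eq:power} gives
\[
1+v(X+Y)=p\,v(Z)\ge p/d>2.
\]
Thus $v(f(1))>1$, and again $p\mid c$.

Therefore $f_*\equiv0\pmod p$. Write $f\equiv T^if_0\pmod p$, where $f_0\in\F_p[T]$ has nonzero constant term and degree $e\le(p-1)/2$. For some $a$ with $0\le a<p$ we have
\[
f_0(T)=\pm T^{a}\cdot T^ef_0(T^{-1})\quad\text{in }\F_p[T]/(T^p-1).
\]
The monomials $T^a$ and $T^{a+e}$ occur on the right. The first forces $a\le e$. Then $a+e\le p-1$, so the second forces $a+e\le e$. Hence $a=0$, and $f_0(T)=\pm T^ef_0(T^{-1})$ as polynomials.
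\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $d_0$ be the degree of $\overline D_0$. If $d_0=0$, then Theorem~\ref{thm:rigid} gives $D=\sum m_iC_i$, which is false. So $d_0>0$.

Let $\sigma\in S_3$ be a transposition. Renumbering the $C_i$, we may assume that $\sigma$ interchanges $C_1$ and $C_2$ and that $m_1\le m_2$. By Lemma~\ref{lem:kummer}, the rational divisors
\[
D+(m_2-m_1)C_1\qquad\text{and}\qquad\sigma D+(m_2-m_1)C_2
\]
both reduce to $\overline D_0+m_2\overline C_1+m_2\overline C_2+m_3\overline C_3$. The multiplicities in this reduction are at most $d$, and the sum in Proposition~\ref{prop:rigid} is at most
\[
(2d_0-1)+2m_2+m_3\le2d-1\le p-2 .
\]
So the two divisors are equal. Since no $C_i$ occurs in $D$ or $\sigma D$, it follows that $\sigma D=D$. This proves the first assertion.

A point of $F$ fixed by a $3$-cycle is $P_\pm$. A point fixed by a transposition is either some $C_i$, or has two equal coordinates and degree $p$. Thus if $P\ne P_\pm$, the six points $\sigma P$, $\sigma\in S_3$, are distinct conjugates of $P$, all defined over $\Q(P)$. Each determines an automorphism of $\Q(P)$. These automorphisms form a group isomorphic to $S_3$, because the actions of $S_3$ and of the Galois group commute. In particular $6\mid d$.
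\end{proof}

Corollary~\ref{cor:fields} follows at once. For its second part, note that none of the fields listed has a subfield on which $S_3$ acts faithfully.

\begin{proof}[Proof of Corollary~\ref{cor:test}]
On $\ell$ put $q=-(XY+YZ+ZX)$ and $e=XYZ$. Waring's formula gives
\[
\frac{X^p+Y^p+Z^p}{p}=\sum_{2i+3j=p}\frac{(i+j-1)!}{i!\,j!}\,q^ie^j ,
\]
and modulo $p$ this is a monomial in $q$ and $e$ times $\Psi_p(q^3/e^2)$. At $(x:1-x:-1)$ the left side is $-L(x)$.

Let $D$ be the Galois orbit of a nontrivial point of degree at most $d$. By Theorem~\ref{thm:main}, $D$ consists of at most $d/6$ orbits of $S_3$. The values of $q^3/e^2$ on $\overline D$ therefore form a Frobenius-stable set with at most $d/6$ elements. By Lemma~\ref{lem:discs}, each value is $0$, $\infty$ or a root of $\Psi_p$, and by hypothesis only $0$ and $\infty$ can occur. So $\overline D$ is supported on the reductions of the trivial points, with equal multiplicities at $\overline P_+$ and $\overline P_-$. Theorem~\ref{thm:rigid} now shows that $D$ is supported on trivial points, a contradiction.

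Finally, $\Psi_{19}=T^2+7T+3$ has no root in $\F_{19}$, and $\Psi_{23}=T^3+12T^2+14T+1$ has no root in $\F_{23}$.
\end{proof}

\section{Irregular primes}\label{sec:irregular}

Regularity has entered the argument only in the last sentence of the proof of Proposition~\ref{prop:congruence} and in Lemma~\ref{lem:kummer}. We give a substitute for each. Assume that $p$ is irregular, so that $p\ge37$.

Let $\mathrm{Cl}(i)$ be the $\kappa^i$-eigenspace of the class group of $K$ modulo $p$. We use three known results.
\begin{enumerate}
\item Herbrand's theorem: if $k$ is even, $2\le k\le p-3$ and $p\nmid B_k$, then $\mathrm{Cl}(1-k)=0$ \cite[Theorem~6.17]{Wa}.
\item Kurihara's theorem: $\mathrm{Cl}(-2)=0$ \cite{Ku}.
\item For every $b$ we have $J[\lambda^3]\subset J(K)$ and $K(J[\lambda^4])=K(\eta^{1/p})$ (\cite{Gr}; see \cite[\S2]{MT}).
\end{enumerate}

\begin{lemma}\label{lem:irregular}
If $p\nmid B_{p-3}$ and \eqref{eq:cup} holds, then so does the conclusion of Proposition~\ref{prop:congruence}.
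\end{lemma}

\begin{proof}
By (3), $\mathcal G$ acts on $J[\lambda^4]\simeq\F_p[\lambda]/(\lambda^4)$ as multiplication by $1+\chi\lambda^3$, where $\chi:\mathcal G\to\F_p$ is a nonzero multiple of the Kummer character of $\eta$. Since $p$ is irregular, $H^2(\mathcal G,\F_p)\ne0$, and \eqref{eq:cup} implies $\chi\ne0$. Hence $J(K)[\lambda^\infty]=J[\lambda^3]$.

Suppose that \eqref{eq:congruence} fails. As in the proof of Proposition~\ref{prop:congruence}, we obtain $R\in J(E)$ and $Q_1=\lambda^nR\in J(K)$ satisfying \eqref{eq:division} and \eqref{eq:claim}.

We first show that $n\le3$. In the cohomology sequence of
\[
0\to J[\lambda]\to J[\lambda^4]\to J[\lambda^3]\to0,
\]
the image of the map $H^1(\mathcal G,J[\lambda^3])\to H^2(\mathcal G,J[\lambda])$ is $\chi\cup H^1(\mathcal G,\F_p)$. By \eqref{eq:cup} this is the whole group. So the map
\[
H^2(\mathcal G,J[\lambda])\to H^2(\mathcal G,J[\lambda^4])
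\]
is zero. Under the Weil pairing, the inclusion $J[\lambda]\to J[\lambda^4]$ is dual, up to a unit, to $\lambda^3:J[\lambda^4]\to J[\lambda]$. By Poitou--Tate duality \cite[(8.6.7)]{NSW}, every class in $H^1(\mathcal G,J[\lambda^4])$ that is trivial at $w$ therefore maps to zero in $H^1(\mathcal G,J[\lambda])$. If $n\ge4$, the class of $Q_1$ in $H^1(\mathcal G,J[\lambda^4])$ is trivial over $E$, and hence over $K_w$ since $[E:K_w]=2$. It would follow that $Q_1\in\lambda J(K)$, contrary to \eqref{eq:claim}.

Now let $\sigma\in\Gal(K/\Q)$, and write $\sigma(\lambda)=u\lambda$, so that $u\equiv\kappa(\sigma)\pmod\lambda$. Since $\lambda^{m-n}Q_1\in J(\Q)$, we have
\[
u^{m-n}\sigma(Q_1)-Q_1\in J(K)[\lambda^\infty]=J[\lambda^3].
\]
Similarly, for $Q'\in J[\lambda^3]$ we have $\lambda^2Q'\in J(\Q)$, so that $u^2\sigma(Q')-Q'\in J[\lambda^2]\subset\lambda J(K)$. The map $\delta$ is Galois equivariant and $m\equiv-1\pmod{p-1}$. Hence $\delta(J[\lambda^3])$ lies in the $\kappa^{-2}$-eigenspace of $K^\times/K^{\times p}$, and $\delta(Q_1)$ has components only in the eigenspaces of $\kappa^{n+1}$ and $\kappa^{-2}$.

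By \eqref{eq:claim}, one of these components defines a nontrivial unramified extension of $K$. Such a class in the $\kappa^i$-eigenspace forces $\mathrm{Cl}(1-i)\ne0$. So one of the groups
\[
\mathrm{Cl}(0),\quad\mathrm{Cl}(-1),\quad\mathrm{Cl}(-2),\quad\mathrm{Cl}(-3),\quad\mathrm{Cl}(3)
\]
is nonzero. But the first vanishes because $\Q$ has class number one, and the third vanishes by (2). The others vanish by (1), with $k=2$, $4$ and $p-3$.
\end{proof}

\begin{lemma}\label{lem:eichler}
In the notation of Section~\ref{sec:points}, if $(\gamma+1)(\gamma+2)d\le p-3$, then $\overline D_0$ is invariant under $S_3$.
\end{lemma}

\begin{proof}
Again it suffices to compare the multiplicities of $t$ and $1/t$ as roots of $f$ modulo $p$. The classes of the conjugates of $\mathfrak a$ under $\zeta\mapsto\zeta^a$, for $1\le a\le\gamma+1$, are killed by $p$ and so are linearly dependent. Hence \eqref{eq:real} applies to $\alpha=\prod_af(\zeta^a)^{n_a}$ for some integers $0\le n_a<p$, not all zero.

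Write $f\equiv(T-1)^mf_1\pmod p$ with $f_1\in\F_p[T]$ and $f_1(1)\ne0$, and put $h(T)=f_1(T)/f_1(T^{-1})$. Under the identification of $\Z[\zeta]/(p)$ with $\F_p[T]/(T-1)^{p-1}$, we obtain
\[
\prod_ah(T^a)^{n_a}\equiv\pm T^{j}\pmod{(T-1)^{p-1-m}}
\]
for some $j$. Put $\Lambda=Th'/h$. Taking logarithmic derivatives, we find that
\begin{equation}\label{eq:eichler}
\sum_aa\,n_a\,\Lambda(T^a)-j
\end{equation}
vanishes at $T=1$ to order at least $p-2-m$.

The function $\Lambda$ has at most $2(d-m)$ poles, all simple, and it is finite at $0$ and $\infty$. So \eqref{eq:eichler} has at most $(d-m)(\gamma+1)(\gamma+2)$ poles, counted with multiplicity. This number is less than $p-2-m$, so \eqref{eq:eichler} is identically zero.

If $\Lambda$ were not constant, we could write $\Lambda=\Lambda(0)+cT^i+\cdots$ with $c\ne0$. For the least $a$ with $n_a\ne0$, the term $an_acT^{ai}$ in \eqref{eq:eichler} could not cancel. Thus $\Lambda$ is constant, and the order of $h$ at every $t\in\overline\F_p^\times$ is divisible by $p$. This order is the difference of the two multiplicities, and its absolute value is at most $d<p$. So it is zero.
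\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:irregular}]
For regular $p$ there is nothing more to prove. For irregular $p$, repeat the proofs of Proposition~\ref{prop:rigid} and Theorems~\ref{thm:rigid} and~\ref{thm:main}, using Lemma~\ref{lem:irregular} in place of Proposition~\ref{prop:congruence} and Lemma~\ref{lem:eichler} in place of Lemma~\ref{lem:kummer}.
\end{proof}

\end{document}
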